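\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\e{\epsilon}
\def\dist{\operatorname{dist}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}

\begin{document}

\title{Embedding graphs with strongly sublinear separators into optimal hypercubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For graphs $G$ and $H$, let $B(G,H)$ be the least $D$ such that some one to one map $V(G)\rightarrow V(H)$ sends adjacent vertices to vertices at distance at most $D$. Let $Opt(G)$ be the hypercube of dimension $\lceil \log_2|V(G)|\rceil$.

Suppose that $G$ has maximum degree at most $\Delta$, and that every $t$-vertex subgraph of $G$ has a balanced separator of size at most $\Delta t^{1-\e}$. We prove that
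$$B(G,Opt(G))\le C(\e)\log\Delta ,$$
by an embedding with edge congestion at most $C(\e)\Delta\log\Delta$. The order $\log\Delta$ is best possible. In particular, bounded degree planar graphs, bounded degree graphs excluding a fixed minor, and arbitrary subgraphs of grids of fixed dimension all embed in their optimal hypercubes with constant dilation and constant congestion. Earlier separator theorems of this kind required separators of constant or polylogarithmic size. The proof uses a height function derived from the separators, the Lov\'asz Local Lemma, and Hamming codes.
\end{abstract}

\section{Introduction}

Graphs are finite and simple unless stated otherwise. We write $|G|$ for $|V(G)|$, $G\times H$ for the cartesian product, $K_t$ for the complete graph on $t$ vertices, and $Q_n$ for the hypercube on $\{0,1\}^n$. Logarithms have base $2$.

\subsection{Background and main result}

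An \textit{embedding} of $G$ into $H$ consists of a one to one map $f:V(G)\rightarrow V(H)$ and, for each edge $uv$ of $G$, a \textit{routing path} in $H$ from $f(u)$ to $f(v)$. Its \textit{dilation} is the greatest length of a routing path, and its \textit{congestion} is the greatest number of routing paths through one edge of $H$. If both are bounded, then the network $H$ can run any computation of $G$ with constant slowdown. Following Miller, Pritikin and Sudborough \cite{MPS}, we write $B(G,H)$ for the least possible dilation, and $Opt(G)$ for the \textit{optimal hypercube} $Q_n$, $n=\lceil\log|G|\rceil$. A basic problem of the subject is to determine which graphs can be simulated in this way by their optimal hypercubes; see \cite{Lei} and \cite{LSt}.

One line of work treats grids $G=[a_1\times\cdots\times a_k]$. Chan \cite{Ch} proved that $B(G,Opt(G))\le 2$ for $k=2$ and that $B(G,Opt(G))\le 4k+1$ in general. In \cite{MPS} the second bound is lowered to $3k$ when every $a_i\ge 2^{22}$. These constructions use the product structure of the grid. They do not pass to subgraphs, because the optimal hypercube of a subgraph may be far smaller than that of the grid containing it.

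A second line of work assumes only that $G$ has small separators. Bhatt, Chung, Leighton and Rosenberg \cite{BCLR} obtained constant dilation and congestion for bounded degree graphs with separators of size $O(1)$, and showed that bounded degree alone is not enough. Heun and Mayr \cite{HM1} obtained dilation $3\lceil\log((\Delta+1)(w+1))\rceil+8$ for graphs of maximum degree $\Delta$ and treewidth $w$. In \cite{HM2} they obtained dilation $O(\log\Delta)$ and congestion $\Delta^{O(1)}$ for graphs with extended edge bisectors of polylogarithmic size. See also \cite{Ob} and the table of results in \cite{Ma}.

Planar graphs and meshes typically need separators whose size is a power of $|G|$. The treewidth bound then has the same order as the diameter of $Opt(G)$. Embeddings of planar graphs with small \textit{average} edge length are given in \cite{DDSV}, and embeddings with small congestion but long routing paths in \cite{Ma}. We know of no published constant bound on $B(G,Opt(G))$ even for bounded degree planar graphs.

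Let $0<\e\le 1$ and $\Delta\ge 2$. Call $G$ \textit{$(\e,\Delta)$-separable} if it has maximum degree at most $\Delta$, and every subgraph with $t$ vertices has a set of at most $\Delta t^{1-\e}$ vertices whose removal leaves components with at most $2t/3$ vertices each. Our main result, Theorem \ref{main}, is the following.
\begin{quote}
\textit{Every $(\e,\Delta)$-separable graph $G$ has an embedding into $Opt(G)$ with dilation at most $C\log\Delta$ and congestion at most $C\Delta\log\Delta$, where $C$ depends only on $\e$.}
\end{quote}
Thus the theorem of \cite{BCLR} holds for separators of size $O(t^{\alpha})$, for every $\alpha<1$. No spare hypercube vertices are needed: when $|G|$ is a power of $2$ the map is a bijection. The order $\log\Delta$ is already necessary for trees. Corollary \ref{classes} gives the consequences for minor-free graphs, geometric graphs, and subgraphs of grids.

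\subsection{Some notation}

We fix $\e$. The constants $C_0,C_1,\ldots$ and those implicit in $O(\cdot)$ depend only on $\e$. We also fix an integer $n\ge2$, later to be the dimension of $Opt(G)$. \textit{In Sections \ref{heights} through \ref{construction} every graph has at most $2^n$ vertices.}

An \textit{$r$-ball of $H$} is the set of vertices within distance $r$, measured in $H$, of some vertex of $H$. The power $H^w$ joins two vertices when their distance in $H$ is at most $w$. We write $N[v]$ and $N[T]$ for closed neighborhoods.

For real $q\ge2$, call $G$ \textit{$q$-divisible} if it has maximum degree at most $q$ and the following holds. For every $X\subseteq V(G)$ and every real $M\ge1$ there is a set $S\subseteq X$ with $|S|\le qM^{-\e}|X|$ such that each component of $G[X-S]$ has at most $M$ vertices. This property is preserved when we increase $q$ or add isolated vertices.

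An \textit{addressing} of $G$ with coordinate set $I$ assigns to each vertex $v$ a vector $(a_i(v))_{i\in I}$ of arbitrary symbols. An \textit{$i$-class} is a maximal set of vertices on which $a_i$ is constant. The \textit{variation} of the addressing is the maximum, over $v\in V(G)$, of the number of $i\in I$ for which $a_i$ is not constant on $N[v]$. Appendix 2 lists the recurring notation.

\section{The height function}\label{heights}

Balls in a graph with small separators can grow exponentially, as they do in a binary tree. In this section we assign heights to the vertices so that such growth is confined to the downward direction. We begin with two facts about divisibility.

\begin{lemma}\label{divisible}
Every $(\e,\Delta)$-separable graph is $q$-divisible for $q=\Delta/(1-(2/3)^{\e})$.
\end{lemma}

\begin{proof}
Start with $G[X]$. While some component has $t>M$ vertices, remove a separator from it and charge $\Delta t^{-\e}$ to each of its $t$ vertices. The values of $t$ for which a given vertex is charged all exceed $M$, and each is at most $2/3$ of the one before. So that vertex is charged at most $\Delta M^{-\e}\sum_{j\ge0}(2/3)^{\e j}=qM^{-\e}$.
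\end{proof}

\begin{lemma}\label{transfer}
Let $G$ be $q$-divisible, and let $H$ be a graph with $V(H)\subseteq V(G)$. Suppose each $y\in V(H)$ belongs to a set $R(y)$ of at most $b$ vertices which is connected in $G$. Suppose also that each vertex of $G$ lies in at most $b$ of these sets, and that $R(y)\cap R(z)\neq\emptyset$ for all $yz\in E(H)$. Then $H$ is $qb^2$-divisible.
\end{lemma}

\begin{proof}
The degrees in $H$ are at most $b^2$. Given $X\subseteq V(H)$ and $M$, let $X'=\bigcup_{y\in X}R(y)$. Choose $S'\subseteq X'$ with $|S'|\le qM^{-\e}b|X|$ so that the components of $G[X'-S']$ have at most $M$ vertices. Let $S=\{y\in X: R(y)\cap S'\ne\emptyset\}$. Then $|S|\le b|S'|$, and each component of $H[X-S]$ lies within one component of $G[X'-S']$.
\end{proof}

Given $Y\subseteq V(G)$, say that $v\notin Y$ \textit{$r$-reaches} $y\in Y$ if some path from $v$ to $y$ of length at most $r$ meets $Y$ only in $y$. The next statement is a form of the closure lemma of Drange et al.\ \cite{Dr}. We need polynomial dependence on $q$ as well as on $r$, so a complete proof is given in Appendix 1.

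\begin{lemma}\label{closure}
Let $G$ be $q$-divisible and $r\ge1$ an integer. There is $b=(qr)^{O(1)}$ such that every $X\subseteq V(G)$ is contained in a set $Y$, with $|Y|\le b|X|$, for which each vertex outside $Y$ $r$-reaches at most $b$ vertices of $Y$.
\end{lemma}

\begin{lemma}\label{isolate}
Let $G$ be $q$-divisible and $r\ge1$ an integer. There is $M_0=(qr)^{O(1)}$ such that for every $X\subseteq V(G)$ there is $Z\subseteq V(G)$, with $|Z|\le |X|/(16q)$, for which each $r$-ball of $G-Z$ contains at most $M_0$ vertices of $X$.
\end{lemma}

\begin{proof}
Take $b$ and $Y$ from Lemma \ref{closure}, with $2r$ in place of $r$. Define $H$ on $Y$ by joining two vertices if $G$ has a path between them of length at most $2r$ with no interior vertex in $Y$. Fix one such path for each edge of $H$. By considering the second vertex of such a path, we see that $H$ has maximum degree at most $qb$.

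Let $R(y)$ consist of $y$ and the vertices of the paths fixed for the edges at $y$. Then $|R(y)|\le 2rqb+1$. A vertex outside $Y$ lies in at most $b$ of these sets, and a vertex of $Y$ lies in at most $qb+1$. By Lemma \ref{transfer}, $H$ is $q'$-divisible with $q'=(qr)^{O(1)}$.

Put $M_0=(16qq'b)^{1/\e}$. There is $Z\subseteq Y$ with $|Z|\le |Y|/(16qb)\le|X|/(16q)$ such that the components of $H-Z$ have at most $M_0$ vertices. Two vertices of $X$ in one $r$-ball of $G-Z$ are joined by a path of length at most $2r$ in $G-Z$. Breaking this path at its vertices in $Y$ shows that they lie in the same component of $H-Z$.
\end{proof}

A \textit{height function} on $G$ is a map $\ell$ from $V(G)$ to the nonnegative integers with $|\ell(u)-\ell(v)|\le1$ for every edge $uv$. We let $G_s$ be the subgraph induced by the vertices of height at most $s$.

\begin{theorem}\label{height}
Let $G$ be $q$-divisible and $r\ge1$ an integer. There are $M=(qrn)^{O(1)}$ and a height function on $G$ such that, for all $s,j\ge0$, each $r$-ball of $G_s$ contains at most $M^{j+1}$ vertices of height at least $s-j$.
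\end{theorem}

\begin{proof}
A \textit{token} is a pair $(v,s)$ with $v\in V(G)$ and $s\ge0$ an integer. Its weight is $(4q)^s$. We define sets of tokens $\cT_0,\cT_1,\ldots$, starting from $\cT_0=V(G)\times\{0\}$. Given $\cT_g$, let $X_{g,s}=\{v:(v,s)\in\cT_g\}$, and let $Z_{g,s}$ be the set that Lemma \ref{isolate} provides for $X_{g,s}$. Then $\cT_{g+1}$ consists of

\smallskip
\noindent(i) the tokens $(z,s+1)$ with $s\ge 0$ and $z\in Z_{g,s}$, and

\noindent(ii) the tokens $(u,s-1)$ with $s\ge1$ and $u$ adjacent to a vertex of $X_{g,s}$.
\smallskip

\noindent Each of these two kinds has total weight at most a quarter of that of $\cT_g$. Since $\cT_0$ has weight at most $2^n$, the set $\cT_{n+1}$ is empty. Let $\ell(v)$ be the largest $s$ for which $(v,s)$ lies in some $\cT_g$. By (ii), $\ell$ is a height function.

Every vertex of height $s$ lies in one of $X_{0,s},\ldots,X_{n,s}$. By (i), $G_s$ is a subgraph of $G-Z_{g,s}$ for each $g$. So an $r$-ball of $G_s$ contains at most $M_1=(n+1)M_0$ vertices of height $s$.

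Put $M=3qM_1$ and use induction on $j$, the case $j=0$ being done. Consider the $r$-ball of $G_s$ about $v$, and a vertex $u$ in it of height less than $s$. Take a shortest path from $v$ to $u$ in $G_s$. Either it lies in $G_{s-1}$, or the part after its last vertex of height $s$ does. Hence all such $u$ are covered by at most $qM_1+1$ many $r$-balls of $G_{s-1}$. The number of vertices to be counted is therefore at most $M_1+(qM_1+1)M^{j}\le M^{j+1}$.
\end{proof}

\section{The idea of the general construction, with examples}

This section is informal and is not used in the proofs. Suppose that $q$ is bounded and $|G|=2^n$.

We look for an addressing of bounded variation, and then replace each symbol by a random string of a prescribed width. Adjacent vertices will then differ in boundedly many coordinates. Suppose the coordinates can be ordered so that a coordinate preceded by $\beta$ bits has classes of size at most $n^{O(1)}2^{\beta}$. Reveal the coordinates from last to first. Each one splits the current sets of vertices almost evenly, because these sets are much larger than its classes. The order may depend on the vertex, provided few different orders occur.

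Two examples show what must be combined. In a complete binary tree, let $\ell$ be the distance to the leaves. A vertex can record its ancestor of height $s$ in coordinate $s$ mod $n$. The variation is bounded, and the right order for $v$ starts at coordinate $\ell(v)$. In a square grid we may take $\ell=0$. A vertex can record the square containing it in each of many tilings. The tilings must then be shifted so that few of their boundaries pass through one vertex.

Theorem \ref{height} lets us do both at once. A \textit{slab} is the set of vertices whose heights lie in an interval. We partition each slab at random, several times, and each vertex records its parts in all the slabs containing it. We do this in a coarse version of $G$, in which one edge stands for about $\sqrt n$ edges of $G$. There the variation is $O(\sqrt n)$. Spreading the changes over $\sqrt n$ steps in $G$ makes it $O(1)$. The resulting \textit{coarse addressing} distinguishes vertices up to sets of size $2^{O(\sqrt n)}$.

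Only $O(\sqrt n)$ further bits are needed. For so few bits the hypercube offers a cheaper kind of coordinate: by means of a Hamming code, a word of about $\frac14\log n$ bits can be changed arbitrarily in two steps. A \textit{fine addressing} using such words brings the size of the sets down to $n^{O(1)}$. Hall's theorem makes the sets exactly equal in size, and a bounded number of additional words then tells their members apart.

\section{Tools for the general construction}

\subsection{Partitions of slabs}

We use a truncated version of the random shift partition of Miller, Peng and Xu \cite{MPX}. The device of combining locally determined random partitions with the Local Lemma comes from Krauthgamer and Lee \cite{KL}, who used it for graphs of polynomial growth.

\begin{lemma}\label{clocks}
Let $p\ge2n$ be an integer. Give the vertices $x$ of a graph $H$ independent exponential random variables $\xi_x$ of mean $1$. For $v\in V(H)$, let $c(v)$ be the vertex $x$ that minimizes $\xi_xe^{\dist(v,x)/p}$ subject to $\dist(v,x)\le p^2$. Then $\Pr[c(u)\ne c(v)]\le 2/p$ for every edge $uv$.
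\end{lemma}

\begin{proof}
Let $\omega_v(x)=e^{-\dist(v,x)/p}$ if $\dist(v,x)\le p^2$, and $\omega_v(x)=0$ otherwise. Let $\omega^-$ and $\omega^+$ be the pointwise minimum and maximum of $\omega_u$ and $\omega_v$, and put $\Sigma=\sum_x\omega^+(x)\ge1$. If $\xi_x/\omega^-(x)<\xi_y/\omega^+(y)$ for all $y\neq x$, then $c(u)=c(v)=x$. This event has probability at least $\omega^-(x)/\Sigma$. Hence
$$\Pr[c(u)\ne c(v)]\le \frac1\Sigma\sum_x(\omega^+(x)-\omega^-(x)).$$
A term with $\omega^-(x)>0$ is at most $\omega^+(x)/p$. Every other term is $0$ or $e^{-p}$. So the probability is at most $1/p+2^ne^{-p}\le 1/p+e^{-p/2}\le2/p$.
\end{proof}

Say that a partition of a set $W\subseteq V(G)$ \textit{cuts at $v$} if $v\in W$ and some neighbor of $v$ in $W$ lies in a different part from $v$.

\begin{theorem}\label{slabs}
There is a positive integer $C_0$ with the following property. Let $k,m\ge1$ be integers, and let $G$ be $q$-divisible with $q\ge\max\{n,km\}$. Then there are a height function $\ell$ and, for each $s\ge0$, partitions $\cP_{s,1},\ldots,\cP_{s,m}$ of the slab $V_s=\{v:s-k<\ell(v)\le s\}$ such that the following hold.

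\smallskip
\noindent{\rm(a)} For $0\le j<k$, each part of $\cP_{s,i}$ has at most $q^{C_0(j+1)}$ vertices of height $s-j$.

\smallskip
\noindent{\rm(b)} For each $v$ there are at most $C_0k$ pairs $(s,i)$ such that $\cP_{s,i}$ cuts at $v$.
\end{theorem}

\begin{proof}
Let $p=\lceil q^4\rceil$. Take $\ell$ and $M$ from Theorem \ref{height} with $r=2p^2+2$. Then $M\le q^{C_1}$ for an integer constant $C_1$, and we put $C_0=C_1+3$. Independently for each $(s,i)$, apply Lemma \ref{clocks} to $G[V_s]$, and let $\cP_{s,i}$ be the partition according to the value of $c(v)$. Each part lies in a $p^2$-ball of $G_s$, which gives (a).

For (b), a vertex $v$ lies in exactly $k$ slabs. Each of the $km$ partitions of these slabs cuts at $v$ with probability at most $2q/p\le q^{-2}$, and they do so independently. So the event $A_v$ that at least $C_0k$ of them cut at $v$ has probability at most $(km/q^2)^{C_0k}\le q^{-C_0k}$.

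Whether $\cP_{s,i}$ cuts at $v$ depends only on the variables of that partition within distance $p^2+1$ of $v$ in $G[V_s]$. Thus $A_u$ and $A_v$ share a variable only if $u$ and $v$ are within distance $r$ in some $G[V_s]$. By Theorem \ref{height} there are at most $kM^k$ such $u$, including $v$ itself. Since $e\cdot kM^k\cdot q^{-C_0k}\le ekq^{-3k}\le1$, the Local Lemma \cite{AS} gives an outcome in which no $A_v$ occurs.
\end{proof}

\begin{corollary}\label{coloring}
There is an integer $d=d(\e)$ such that the vertices of every $q$-divisible graph can be colored with $d$ colors so that each monochromatic component has at most $(qn)^{O(1)}$ vertices.
\end{corollary}

\begin{proof}
Apply Theorem \ref{slabs} with $k=1$, $m=C_0+1$, and $qnm$ in place of $q$. For each $v$ choose $i(v)$ so that $\cP_{\ell(v),i(v)}$ does not cut at $v$. Give $v$ the color $(\ell(v)\bmod 2,\ i(v))$. Adjacent vertices of the same color have the same height, and lie in the same part of the chosen partition. So each monochromatic component lies in one part, and (a) bounds its size.
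\end{proof}

\subsection{Lifting addresses from a coarser graph}

The next lemma divides variation by a factor of about $w$, at the price of larger classes. It is a discrete version of the partition of unity argument for covers of bounded multiplicity, familiar from the theory of asymptotic dimension (see \cite{BBE} for that notion in graphs).

\begin{lemma}\label{lift}
Let $G$ be $q$-divisible and $w\ge1$ an integer. There are a number $q'=(q^wn)^{O(1)}$, a $q'$-divisible graph $H$, and a surjection $\pi:V(G)\rightarrow V(H)$ with fibers of size at most $q'$, such that every addressing $a$ of $H$ of variation at most $m$ has a \emph{lift} $\tilde a$. This is an addressing of $G$ on the same coordinates with the following properties.

\smallskip
\noindent{\rm(a)} The variation of $\tilde a$ is at most $2d\lceil m/w\rceil$.

\smallskip
\noindent{\rm(b)} The image under $\pi$ of each $i$-class of $\tilde a$ meets at most $d$ of the $i$-classes of $a$.
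\end{lemma}

\begin{proof}
The $w$-balls of $G$ have at most $q^{2w}$ vertices. Using them as the sets $R(y)$ in Lemma \ref{transfer}, we see that $G^{2w}$ is $q^{4w+1}$-divisible. Color $G^{2w}$ by Corollary \ref{coloring}, and call its monochromatic components \textit{clusters}. Each cluster has at most $(q^wn)^{O(1)}$ vertices. A $w$-ball of $G$ is a clique of $G^{2w}$, so it meets at most $d$ clusters.

Let $H$ have the clusters as vertices, two being adjacent when their distance in $G$ is at most $w$. Let $\pi(v)$ be the cluster containing $v$. For a cluster $U$, the set $R(U)=\{v:\dist_G(v,U)\le w\}$ is connected in $G$ and has at most $q^{2w}|U|$ vertices. Each vertex lies in at most $d$ of these sets. Identifying each cluster with one of its vertices, we get from Lemma \ref{transfer} that $H$ is $(q^wn)^{O(1)}$-divisible.

Now let $a$ be given, with coordinate set $I$. Let $I_U$ be the set of coordinates that are not constant on the closed neighborhood of $U$ in $H$, so that $|I_U|\le m$. Choose $t_U:I\rightarrow\{1,\ldots,w\}$ taking each value at most $\lceil m/w\rceil$ times on $I_U$. The symbols of $\tilde a$ are sets of symbols of $a$, namely
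$$\tilde a_i(v)=\{a_i(U): U \mbox{ is a cluster with } \dist_G(v,U)<t_U(i)\}.$$
This set has at most $d$ members, and $a_i(\pi(v))$ is one of them. Part (b) follows.

For (a), fix $v$, and suppose that $\tilde a_i(u)\ne\tilde a_i(v)$ for some neighbor $u$ of $v$. Write $\{u,v\}=\{x,y\}$ so that some symbol lies in $\tilde a_i(x)$ but not in $\tilde a_i(y)$. This symbol is $a_i(U)$ for a cluster $U$ with $\dist_G(x,U)<t_U(i)\le\dist_G(y,U)$. Thus
$$t_U(i)=\dist_G(y,U)=\dist_G(x,U)+1\le w.$$
Since $a_i(\pi(y))\in\tilde a_i(y)$, we have $a_i(\pi(y))\ne a_i(U)$. So $\pi(y)$ is a neighbor of $U$ in $H$, and $i\in I_U$. There are at most $d$ possibilities for $U$, because $U$ meets the $w$-ball about $v$. For each of them, $t_U(i)$ is $\dist_G(v,U)$ or $\dist_G(v,U)+1$. This leaves at most $2d\lceil m/w\rceil$ possibilities for $i$.
\end{proof}

\subsection{A labeling of hypercubes}

The following is the classical partition of the hypercube into stars centered at the words of a Hamming code. We use a basis of words of weight three.

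\begin{lemma}\label{hamming}
Let $\rho\ge1$ and $m\ge 0$ be integers with $m(2^\rho-1)\le n$, and let $Y=(K_{2^\rho})^m\times Q_{n-\rho m}$, the power being cartesian. There is a bijective embedding $\Gamma:Y\rightarrow Q_n$ of dilation at most $3$ with the following property. For each edge of $Q_n$, some set of at most $4$ vertices of $Y$ meets every edge of $Y$ routed through it.
\end{lemma}

\begin{proof}
Let $p=2^\rho-1$. Index the unit vectors $e_s$ of $\mathbb F_2^p$ by the nonzero $s\in\mathbb F_2^\rho$, and put $e_0=0$. For each $s$ of weight at least $2$, write $s=s'+s''$, where $s'$ and $s''$ are nonzero and have disjoint supports. Put $z_s=e_{s'}+e_s+e_{s''}$. Ordering the indices by weight shows that these $p-\rho$ vectors are independent. So they form a basis for the kernel of the linear map $e_s\mapsto s$. It follows that
$$(t,y)\mapsto e_t+\sum_s y_sz_s$$
is a bijection from $K_{2^\rho}\times Q_{p-\rho}$ to $Q_p$. Route a change of $t$ along a path of length at most $2$. Route a change of $y_s$ from $0$ to $1$ by adding $e_{s'},e_s,e_{s''}$ in this order. Let $\Gamma$ be the product of $m$ copies of this embedding and the identity on $Q_{n-mp}$.

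Fix an edge $xx'$ of $Q_n$. A routing path having it as first or last edge ends at $x$ or $x'$. If it is the middle edge of a path of length $3$, then its direction determines the copy and the index $s$, and the path ends at $x+e_{s'}$ or $x'+e_{s'}$. Take the preimages of these at most four vertices.
\end{proof}

\section{The general construction}\label{construction}

Throughout this section $G$ is $q$-divisible, and we put
$$\tau=\sqrt n+\log q.$$

\subsection{The fine and coarse addressings}

\begin{proposition}[Fine addressing]\label{fine}
For $1\le m\le n$, $G$ has an addressing with coordinates $1,\ldots,m$ and variation $O(\log q)$, in which each $i$-class has at most $(qn)^{O(1)}n^{(i-1)/5}$ vertices.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lift} with $w=\lceil\log n/\log q\rceil$ to obtain $H$ and $q'$. Since $q^w\le qn$, we have $q'=(qn)^{O(1)}$, and we may assume that $q'\ge n$.

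For each $h=1,2,4,\ldots,2^{\lfloor\log n\rfloor}$, apply Lemma \ref{lift} again, now to $H$ and with $h$ in place of $w$. Call the resulting graph $H_h$. The fibers of the map from $H$ to $H_h$ have size at most $(q')^{C_2h}/d$, for a constant $C_2\ge1$. Put $L=\lceil5C_2\log q'/\log n\rceil$. Address $H_h$ with $Lh$ coordinates, using the vertex itself as its symbol in every coordinate. The lift to $H$ has variation at most $2dL$, and its classes have size at most $(q')^{C_2h}$.

Concatenate these addressings of $H$ in order of increasing $h$. There are at least $n$ coordinates, and we keep the first $m$. The variation is at most $2dL(\log n+1)=O(\log(qn))$. If coordinate $i$ comes from $H_h$, then $i-1\ge L(h-1)$. So its classes have size at most
$$(q')^{C_2h}\le (q')^{C_2}n^{L(h-1)/5}\le(q')^{C_2}n^{(i-1)/5}.$$
Finally lift from $H$ to $G$. This multiplies the bound on class sizes by at most $dq'$. The variation becomes $O(\log q)$, because $\log(qn)/w\le2\log q$.
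\end{proof}

The cyclic reuse of coordinates in the next proof is modeled on the randomized tree embeddings of Leighton, Newman, Ranade and Schwabe \cite{LNRS}, with height taking the place of depth in the tree.

\begin{proposition}[Coarse addressing]\label{coarse}
For $1\le m\le n$, $G$ has an addressing with $m$ coordinates and variation $O(\log q)$ with the following property. The vertices can be divided into at most $n$ \emph{types}, and each type can be given an order of the coordinates, so that if $i$ is the $h$'th coordinate in the order of a type, then each $i$-class has at most $2^{O(\tau)}2^{h-1}$ vertices of that type.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lift} with $w=\lceil\sqrt n/\log q\rceil$ to obtain $H$, $\pi$ and $q'$. Since $q^w\le2^\tau$ and $n\le 2^{2\tau}$, we may take $q'=2^{\lceil C_3\tau\rceil}$ for any sufficiently large constant $C_3$. Put $b=C_0\log q'$ and $k=\lceil m/b\rceil$. Then $b=O(\tau)$ and $k\le\lceil\sqrt n\rceil\le n$. For $C_3$ large enough we also have $q'\ge n+b\ge kb$. So Theorem \ref{slabs} applies to $H$, with $b$ partitions of each slab.

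Use the coordinates $(\sigma,i)$, where the \textit{row} $\sigma$ is a residue mod $k$ and $1\le i\le b$. A vertex $x$ of $H$ lies in $V_s$ precisely when $\ell(x)\le s\le\ell(x)+k-1$. Take the one such $s$ with $s\equiv\sigma$, and put
$$a_{\sigma,i}(x)=(s,\ \mbox{the part of $\cP_{s,i}$ containing $x$}).$$
If $\ell(x)<s<\ell(x)+k-1$, then all neighbors of $x$ lie in $V_s$. In that case $a_{\sigma,i}$ is constant on $N[x]$ unless $\cP_{s,i}$ cuts at $x$. So the variation is at most $2b+C_0k=O(\tau)$.

Let the type of $x$ be $\ell(x)$ mod $k$. For type $\theta$, order the coordinates row by row, taking the rows in the order $\theta,\theta+1,\ldots,\theta+k-1$. In row $\theta+j$, a vertex of type $\theta$ whose symbol begins with $s$ has height $s-j$. By Theorem \ref{slabs}(a), a class in that row has at most $2^{b(j+1)}$ vertices of type $\theta$.

Discard any $kb-m$ coordinates, noting that $kb-m<b$. If a coordinate in row $\theta+j$ is now the $h$'th in the order for $\theta$, then $h-1\ge(j-1)b$. So its classes have at most $2^{2b}2^{h-1}$ vertices of type $\theta$.

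Lift to $G$, and give $v$ the type of $\pi(v)$. The last bound is multiplied by at most $dq'=2^{O(\tau)}$. The variation becomes $O(\log q)$, because $\tau/w\le2\log q$.
\end{proof}

\subsection{The map into the hypercube}\label{map}

We now assume that $|G|=2^n$ and that $\tau\le cn$, where $c\le2^{-15}$ is a positive constant chosen below. In particular $n\ge2^{30}$. Let $C_4\ge1$ serve as the implied constant in every $O(\cdot)$ in the statements of Propositions \ref{fine} and \ref{coarse}. Put
$$D=\lceil2C_4\log q\rceil,\qquad \nu=(en/D)^D,\qquad \rho=\lfloor\tfrac12\log(n/\tau)\rfloor,\qquad \Lambda_0=(qn)^{2C_4}.$$
With an integer constant $A\ge 1$, also chosen below, put $m_0=AD$ and $\Lambda=2^{\rho m_0}$. Let
$$m_1=\begin{cases}\lceil2C_4\sqrt n/\rho\rceil&\mbox{if }\log q\le\sqrt n,\\ 0&\mbox{otherwise,}\end{cases}\qquad\qquad m_2=n-\rho(m_0+m_1).$$

\begin{lemma}\label{parameters}
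The constants $A$ and $c$ can be chosen, depending only on $\e$, so that the following hold.

\smallskip
\noindent{\rm(a)} If $\log q\le\sqrt n$, then $2^\rho\ge n^{1/5}$.

\smallskip
\noindent{\rm(b)} $\Lambda\ge n^{10}\nu^2\Lambda_0$.

\smallskip
\noindent{\rm(c)} $(m_0+m_1)2^\rho\le n/2$. In particular $D\le n$, $m_1\le n$, and $m_2\ge n/2$.
\end{lemma}

\begin{proof}
Suppose first that $\log q\le\sqrt n$. Then $n/\tau\ge\sqrt n/2$, so $\rho\ge\frac14\log n-\frac32\ge\frac15\log n$. This proves (a), and it gives
\begin{equation}\label{logs}
\log(en/D)\le10\rho\qquad\mbox{and}\qquad\log(qn)\le6\rho D.
\end{equation}
If instead $\log q>\sqrt n$, then $\log(qn)\le\tau\le D$ and $\log(en/D)\le2\log(n/\tau)\le8\rho$. So (\ref{logs}) holds in this case too. Hence $\log(n^{10}\nu^2\Lambda_0)=O(\rho D)$, with a constant independent of $A$ and $c$. Choose $A$ so that (b) holds.

Now $m_0+m_1=O(\tau)$ and $2^\rho\le\sqrt{n/\tau}$. Their product is $O(\sqrt{\tau n})=O(\sqrt c\,n)$, so (c) holds when $c$ is small enough.
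\end{proof}

Let $Y'=(K_{2^\rho})^{m_1}\times Q_{m_2}$, $Y''=(K_{2^\rho})^{m_0}$ and $Y=Y'\times Y''$, again with cartesian powers. Then $|Y''|=\Lambda$ and $|Y'|=2^n/\Lambda$. We identify the vertices of $K_{2^\rho}$ with the strings of $\rho$ bits. In this way the hypercube $Q'=Q_{n-\rho m_0}$ is a spanning subgraph of $Y'$.

\begin{center}\textbf{Construction of the map $f:G\rightarrow Q_n$}\end{center}

\noindent\textbf{1.} [\textbf{The Addressing Step}] Let $a$ be the concatenation of a fine addressing with $m_1$ coordinates (omitted if $m_1=0$) and a coarse addressing with $m_2$ coordinates. Its variation is at most $D$. Give each fine coordinate \textit{width} $\rho$ and each coarse coordinate width $1$. For each type, order the coordinates by putting the fine ones first, in their natural order, and then the coarse ones in the order of that type.

\smallskip
\noindent\textbf{2.} [\textbf{The Hashing Step}] For each coordinate $i$ and each symbol $\alpha$ occurring in it, choose a uniformly random binary string $g_i(\alpha)$ whose length is the width of $i$. Make all these choices independently. Define $\psi:V(G)\rightarrow V(Y')$ by $\psi(v)=(g_i(a_i(v)))_i$.

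\smallskip
\noindent\textbf{3.} [\textbf{The Equalizing Step}] Choose $\psi':V(G)\rightarrow V(Y')$ with all fibers of size exactly $\Lambda$, such that $\psi'(v)$ and $\psi(v)$ differ in at most one bit for every $v$.
\newline[Comment: Lemmas \ref{balance} and \ref{hall} show that this is possible with high probability.]

\smallskip
\noindent\textbf{4.} [\textbf{The Composition Step}] Choose $\psi'':V(G)\rightarrow V(Y'')$ which is a bijection on each fiber of $\psi'$. Then $F=(\psi',\psi'')$ is a bijection from $V(G)$ to $V(Y)$. Let $f=\Gamma\circ F$, where $\Gamma$ is given by Lemma \ref{hamming}, which applies by Lemma \ref{parameters}(c).

\medskip
The addressing of step 1 has the following property.
\begin{quote}
$(*)$ If the coordinates preceding $i$ in the order of a type have total width $\beta$, then each $i$-class has at most $\Lambda_02^\beta$ vertices of that type.
\end{quote}
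For fine coordinates this follows from Proposition \ref{fine} and Lemma \ref{parameters}(a). For coarse coordinates it follows from Proposition \ref{coarse}, since $2^{C_4\tau}\le2^{\rho m_1}$ when $\log q\le\sqrt n$, and $2^{C_4\tau}\le\Lambda_0$ otherwise.

Put $\delta=1/(n\nu)$. Call a set $W\subseteq V(G)$ \textit{balanced} if
$$\Big|\,|W\cap\psi^{-1}(y)|-\Lambda|W|2^{-n}\Big|\le\delta\Lambda\qquad\mbox{for all }y\in V(Y').$$

\begin{lemma}\label{balance}
A set $W\subseteq V(G)$ fixed before the hashing step is balanced with probability at least $1-2^{-3n}$.
\end{lemma}

\begin{proof}
Let $W'$ be the set of vertices of $W$ of one type. Number the coordinates $1,\ldots,m$ in the order of this type, where $m=m_1+m_2\le n$. Let $\beta_i$ be the total width of the first $i$ of them, so that $2^{-\beta_m}=\Lambda2^{-n}$. An \textit{$i$-cell} is a subset of $W'$, possibly empty, obtained by prescribing the value of $\psi$ in the coordinates $i+1,\ldots,m$. Put $\eta=\delta\Lambda/n^2$. We reveal $g_m,g_{m-1},\ldots,g_1$ in turn, and aim to maintain
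\begin{equation}\label{cells}
\Big|\,|X|2^{-\beta_i}-\Lambda|W'|2^{-n}\Big|\le(m-i)\eta\qquad\mbox{for every $i$-cell }X.
\end{equation}

This holds for $i=m$. Suppose it holds for some $i\ge1$, and let $X$ be an $i$-cell. Then $|X|\le2\Lambda2^{\beta_i}$. Let $x_1,x_2,\ldots$ be the sizes of the intersections of $X$ with the $i$-classes. By $(*)$ and the inequality $2^{\beta_i-\beta_{i-1}}\le n$,
$$\sum_jx_j^2\le\Lambda_02^{\beta_{i-1}}|X|\le2n\Lambda_0\Lambda\,4^{\beta_{i-1}}.$$
Prescribing the value of coordinate $i$ gives an $(i-1)$-cell $X'\subseteq X$. It includes each of these intersections independently, with probability $2^{\beta_{i-1}-\beta_i}$. By Hoeffding's inequality and Lemma \ref{parameters}(b),
$$\Pr\Big[\,\big|\,|X'|2^{-\beta_{i-1}}-|X|2^{-\beta_i}\big|>\eta\Big]\le2\exp\Big(-\frac{\eta^2}{n\Lambda_0\Lambda}\Big)\le2e^{-n^3}.$$
If no such deviation occurs, then (\ref{cells}) holds for $i-1$.

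There are at most $n$ types, at most $n$ values of $i$, and at most $2^n$ cells for each. So, except with probability at most $2n^22^ne^{-n^3}\le2^{-3n}$, (\ref{cells}) holds with $i=0$ for every type. Summing over the types gives a total error of at most $n^2\eta=\delta\Lambda$.
\end{proof}

\begin{lemma}\label{hall}
If $V(G)$ is balanced, then the map $\psi'$ of step 3 exists.
\end{lemma}

\begin{proof}
Let $T\subseteq V(Q')$, and let $\mu$ be the smaller of the sizes of $T$ and its complement. Summing the balance condition over the smaller of these two sets gives $|\psi^{-1}(T)|\le\Lambda|T|+\delta\Lambda\mu$. By the edge isoperimetric inequality for the hypercube, at least $\mu$ edges of $Q'$ leave $T$. So in $Q'$ we have $|N[T]|\ge|T|+\mu/n$. Since $\delta\le1/n$, it follows that $|\psi^{-1}(T)|\le\Lambda|N[T]|$.

This is Hall's condition for assigning each $v$ to a point of $N[\psi(v)]$ with no point used more than $\Lambda$ times. Since $|G|=\Lambda|Q'|$, each point is then used exactly $\Lambda$ times.
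\end{proof}

\section{The dilation and congestion bounds}

If $uv$ is an edge of $G$, then $F(u)$ and $F(v)$ differ in at most $D+2+m_0=O(\log q)$ coordinates of $Y$. Together with Lemma \ref{hamming}, this already bounds the distance from $f(u)$ to $f(v)$. To control congestion as well, we route at random and then apply the rounding theorem of Karp, Leighton, Rivest, Thompson, Vazirani and Vazirani.

\begin{theorem}[\cite{KLR}]\label{rounding}
Let $t>0$, and let $\mathbf M$ be a real matrix in each column of which the positive entries sum to at most $t$ and the negative entries sum to at least $-t$. Then any real vector $x$ can be rounded, each entry to its floor or ceiling, to a vector $\hat x$ such that every entry of $\mathbf M\hat x-\mathbf Mx$ is less than $t$.
\end{theorem}

\begin{lemma}\label{routing}
In the setting of Section \ref{map}, put $\lambda=m_0+1+D$. For some outcome of the hashing step, the bijection $F$ exists and has routing paths in $Y$ of length at most $2\lambda$, with each vertex of $Y$ on $O(q\lambda)$ of them.
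\end{lemma}

\begin{proof}
The \textit{difference set} of an edge $uv$ is $\{i:a_i(u)\ne a_i(v)\}$. It has at most $D$ members, so at most $\min\{\nu,2^n\}$ difference sets occur. For each such set $S$ and each integer $1\le h\le q$, let $W_{S,h}$ be the set of vertices incident with at least $h$ edges whose difference set is $S$. Then
$$\sum_{S,h}|W_{S,h}|=2|E(G)|\le q2^n.$$
These sets do not depend on the hashing step. As $q\le 2^n$, there are at most $4^n$ of them. By Lemma \ref{balance} we may fix an outcome in which they and $V(G)$ are all balanced. By Lemma \ref{hall}, $F$ exists.

Let $uv$ be an edge with difference set $S$. Choose $z$ uniformly among the points of $Y$ that agree with $\psi(u)$, and hence with $\psi(v)$, in all coordinates of $Y'$ outside $S$. Define a \textit{half-walk} from $F(u)$ to $z$ as follows.

\smallskip
\noindent(i) Reset the $m_0$ coordinates of $Y''$ to their values in $z$, one at a time in a fixed order.

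\noindent(ii) Replace $\psi'(u)$ by $\psi(u)$.

\noindent(iii) Reset the coordinates in $S$ to their values in $z$, one at a time in a fixed order.
\smallskip

\noindent Each step follows an edge of $Y$ or stays in place. Define a half-walk from $F(v)$ to the same $z$ in the same way. Together they form a walk from $F(u)$ to $F(v)$ with at most $2\lambda$ steps.

Fix $y\in V(Y)$ and $0\le j\le\lambda$. We claim that the expected number of half-walks that are at $y$ after exactly $j$ steps is at most $2q$.

Suppose first that $j\le m_0$. The starting point must agree with $y$ outside the first $j$ coordinates of $Y''$. Since $F$ is a bijection, this allows at most $q2^{\rho j}$ half-walks. Each is at $y$ with probability $2^{-\rho j}$, and the claim follows.

Now let $j=m_0+1+i$ with $i\ge0$. Fix a difference set $S$ with $|S|\ge i$, and let $P$ be the number of ways to assign values to its first $i$ coordinates. A half-walk from $F(u)$ with difference set $S$ can be at $y$ only if $\psi(u)$ is one of $P$ specified points. It is then at $y$ with probability $1/(P\Lambda)$. By balance, the number of these half-walks with a given value of $\psi(u)$ is at most $\sum_h(\Lambda|W_{S,h}|2^{-n}+\delta\Lambda)$. Summing over $S$, the expectation is at most
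$$\sum_{S,h}\big(|W_{S,h}|2^{-n}+\delta\big)\le q+\nu q\delta\le2q.$$
This proves the claim. So the expected number of walks visiting $y$ is at most $2q(\lambda+1)$.

Put $t=2\lambda+1$. Form a matrix with a column for each edge of $G$ and each choice of $z$ for that edge. Its rows are indexed by $V(Y)\cup E(G)$. A column has entry $1$ at each vertex visited by its walk, entry $-t$ at its own edge, and entry $0$ elsewhere. Apply Theorem \ref{rounding} to the vector $x$ of probabilities, and select the walks whose entries are rounded to $1$.

In the row of an edge, $\mathbf Mx$ has entry $-t$, so $\mathbf M\hat x$ has a negative entry. Hence at least one walk is selected for each edge. The row of $y$ shows that fewer than $2q(\lambda+1)+t$ selected walks visit $y$. Keep one selected walk for each edge, and shorten it to a path.
\end{proof}

\begin{theorem}\label{main}
For every $0<\e\le1$ there is a constant $C$ such that, for all $\Delta\ge2$, every $(\e,\Delta)$-separable graph $G$ has an embedding into $Opt(G)$ with dilation at most $C\log\Delta$ and congestion at most $C\Delta\log\Delta$.
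\end{theorem}

\begin{proof}
Let $n=\lceil\log|G|\rceil$; we may assume that $n\ge2$. By Lemma \ref{divisible}, $G$ is $q$-divisible with $q=O(\Delta)$. Add isolated vertices so that $|G|=2^n$.

If $\sqrt n+\log q>cn$, then $n=O(\log\Delta)$. By permutation routing, every graph with $2^n$ vertices and maximum degree at most $\Delta$ embeds into $Q_n$ with dilation $O(n)$ and congestion $O(\Delta)$ \cite[Theorem 1]{Ma}. This settles that case.

Otherwise Section \ref{map} applies. Compose the embedding of Lemma \ref{routing} with the embedding $\Gamma$ of Lemma \ref{hamming}, and shorten the resulting walks to paths. The dilation is at most $6\lambda=O(\log\Delta)$. If the route of an edge of $G$ uses a given edge of $Q_n$, then its routing path in $Y$ contains one of at most $4$ specified vertices. So the congestion is $O(q\lambda)=O(\Delta\log\Delta)$.
\end{proof}

\begin{corollary}\label{classes}
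{\rm(a)} There is an absolute constant $C$ such that every graph $G$ with no $K_h$ minor and maximum degree at most $\Delta$, $\Delta\ge2$, satisfies $B(G,Opt(G))\le C\log(h\Delta)$. For fixed $h$ and $\Delta$ the embedding has bounded congestion. In particular this applies to planar graphs.

\smallskip
\noindent{\rm(b)} Fix $k$, $p$ and $\Delta$. Let $G$ be a subgraph, of maximum degree at most $\Delta$, of the intersection graph of a family of balls in $\mathbb R^k$ with no point interior to more than $p$ of them. Then $G$ embeds into $Opt(G)$ with bounded dilation and congestion.

\smallskip
\noindent{\rm(c)} Every subgraph $G$ of a $k$-dimensional grid embeds into $Opt(G)$ with dilation and congestion bounded in terms of $k$ alone.
\end{corollary}

\begin{proof}
For (a), a $t$-vertex graph with no $K_h$ minor has a separator of size at most $h^{3/2}\sqrt t$ \cite{AST}, so we may take $\e=1/2$. For (b), the intersection graph of $t$ such balls has a set of at most $C(k,p)t^{1-1/k}$ vertices whose removal leaves components with at most $\frac{k+1}{k+2}t$ vertices \cite{MTTV}. A bounded number of repetitions reduces this fraction to $2/3$. For (c), apply (b) to balls of radius $1/2$ centered at the grid points.
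\end{proof}

\section{Concluding Remarks}

1. The dependence of the dilation on $\Delta$ is optimal. For an integer $\Delta\ge3$, the complete $(\Delta-1)$-ary tree of depth $h\ge 1$ is $(\e,\Delta)$-separable for every $\e\le1$. An embedding of dilation $D$ into its optimal hypercube $Q_n$ places more than $2^{n-1}$ vertices in a ball of radius $Dh$. So $Dh\ge n/2$, and hence $D\ge\frac12\log(\Delta-1)$.

\medskip
\noindent 2. Separators of size $O(t/\log^\alpha t)$, with $0<\alpha<1$, are not enough. Take a cubic expander on $m$ vertices, and replace each edge by a path of length $L=\lceil\log^\alpha m\rceil$ to form $G$. A $t$-vertex subgraph contains $O(t/L)$ of these paths in full, and deleting their ends leaves a forest. So it has a separator of size $O(1+t/L)$.

Consider an embedding of $G$ into $Opt(G)=Q_n$ with dilation $D$. The image has more than $2^{n-1}$ points. By subadditivity of entropy, all but $O(1)$ coordinates take each value on at least a quarter of it. One of these coordinates changes on only $O(D|G|/n)$ edges of $G$. By expansion, any such cut of $G$ has $\Omega(|G|/L)$ edges. So $D=\Omega(\log^{1-\alpha}|G|)$. We do not know where, between this example and Theorem \ref{main}, constant dilation ceases to be guaranteed.

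\medskip
\noindent 3. Our constant is large and grows as $\e$ decreases. For full $k$-dimensional grids, where $\e=1/k$, it therefore does not improve the numerical bounds of \cite{Ch} and \cite{MPS}. It would be interesting to know whether, for fixed $\e$ and $\Delta$ and all sufficiently large $G$, the dilation can be bounded in terms of $\Delta$ alone.

\section{Appendix 1: Proof of Lemma \ref{closure}}

The growing procedure below is that of \cite{Dr}. It stops because $G$ has no dense shallow minor. For a fixed class of graphs, this consequence of small separators is due to Dvo\v r\'ak and Norin \cite{DN}. We argue directly so as to keep track of $q$.

Assume that $X\ne\emptyset$. Put $M=(2400q^3r^3)^{1/\e}$, $\kappa=\lceil18M\rceil$ and $h=2|X|$. We construct disjoint sets $T_1,T_2,\ldots$ with roots $x_i\in T_i$. The first $|X|$ of them are the singletons of $X$.

Suppose that $T_1,\ldots,T_{i-1}$ have union $Y$, and that some $v\notin Y$ $r$-reaches vertices in $\kappa$ different sets $T_j$. Let $J_i$ be a set of $\kappa$ such indices $j$, and choose one witnessing path for each. Let $T_i$ consist of the vertices of these paths that lie outside $Y$, and put $x_i=v$. Then $|T_i|\le\kappa r$, and every vertex of $T_i$ is within distance $r-1$ of $x_i$ in $G[T_i]$. Also $G$ has an edge between $T_i$ and $T_j$ for each $j\in J_i$.

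If the procedure stops with fewer than $h$ sets, then their union satisfies the lemma with $b=2\kappa^2r$. So suppose that it produces $T_1,\ldots,T_h$. We derive a contradiction.

Form a random multigraph $F$ on $\{1,\ldots,h\}$ by joining each $i>h/2$ to $8$ independent uniformly random members of $J_i$. Thus $F$ has $4h$ edges, each given by its own independent trial. An index $j$ lies in at most $q|T_j|\le q\kappa r$ of the sets $J_i$, because the $T_i$ are disjoint. So $\deg_F(j)$ is at most $8$ plus a sum of independent indicators with total mean at most $8qr$. Since $qr\ge2$,
$$\mathbb E\,\deg_F(j)^2\le(8+8qr)^2+8qr\le150q^2r^2.$$
Hence, with probability at least $1/2$,
\begin{equation}\label{degrees}
\sum_j\deg_F(j)^2\le300q^2r^2h.
\end{equation}

Suppose that (\ref{degrees}) holds. For each edge $ij$ of $F$ choose a path from $x_i$ to $x_j$ in $G[T_i\cup T_j]$ with at most $2r$ vertices. The union $W$ of these paths has at most $8rh$ vertices. By divisibility there is $S\subseteq W$ with
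$$|S|\le qM^{-\e}\cdot8rh=\frac{h}{300q^2r^2}$$
such that the components of $G[W-S]$ have at most $M$ vertices. Delete from $F$ every $j$ for which $T_j$ meets $S$. At most $|S|$ indices are deleted. By (\ref{degrees}) and the Cauchy--Schwarz inequality, at most $h$ edges are lost. The path of each remaining edge avoids $S$, so each remaining component of $F$ has at most $M$ vertices.

At least $3h$ edges remain. Taking a spanning forest of them and $2h$ others, we find disjoint sets $\mathcal A$ and $\mathcal B$ of trials, with $|\mathcal B|=2h$, such that

\smallskip
\noindent(i) the graph on $\{1,\ldots,h\}$ formed by the edges from $\mathcal A$ has components of at most $M$ vertices, and

\noindent(ii) each edge from $\mathcal B$ has both ends in one of these components.
\smallskip

Now fix any such pair of sets of trials in advance, and condition on an outcome of the trials in $\mathcal A$ satisfying (i). Then (ii) has probability at most $(M/\kappa)^{2h}\le18^{-2h}$. There are at most $3^{4h}$ pairs $(\mathcal A,\mathcal B)$. So (\ref{degrees}) has probability at most $3^{4h}18^{-2h}=4^{-h}<1/2$, a contradiction. \hfill$\Box$

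\section{Appendix 2: Glossary of notation}

\noindent$\bullet$ $n$, $q$, $\tau$: the dimension of the hypercube, the divisibility parameter, and $\sqrt n+\log q$.

\noindent$\bullet$ $\ell$, $G_s$, $V_s$: the height function, the subgraph of heights at most $s$, and the slab of heights $s-k+1,\ldots,s$.

\noindent$\bullet$ $d$: the number of colors in Corollary \ref{coloring}.

\noindent$\bullet$ $D$, $\nu$: bounds on the variation of the final addressing and on the number of difference sets.

\noindent$\bullet$ $\rho$: the number of bits in a fine coordinate, or in a coordinate of $Y''$.

\noindent$\bullet$ $m_0$, $m_1$, $m_2$: the numbers of coordinates of $Y''$, of fine coordinates, and of coarse coordinates. They satisfy $\rho m_0+\rho m_1+m_2=n$.

\noindent$\bullet$ $\psi$, $\psi'$: the random map from $G$ to $Y'$, and its correction with equal fibers.

\noindent$\bullet$ $\Lambda$, $\delta$: the size of each fiber of $\psi'$, and the relative error allowed for $\psi$.

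\end{document}
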